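\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\def\R{\mathbb R}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cw}{cw}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\dist}{dist}

\title[Width, volume and scalar curvature]{Positive scalar curvature and the optimal growth of widths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the supremum of the widths of three-spheres with scalar curvature at least $6$ and volume at most $V$ is comparable to $\log(2+V)$, for every $V>0$. For the Almgren--Pitts width of closed three-manifolds we find the optimal order of growth in both the volume and the first Betti number. This includes a width-volume inequality that assumes only nonnegative scalar curvature. The proofs combine inverse mean curvature flow, capillary surfaces and orderings of weighted trees.
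\end{abstract}
\maketitle

\section{Introduction}

A positive lower bound on the scalar curvature of a three-manifold controls the area of its connected minimal surfaces of low index. Connected sums show that it does not control the volume. The purpose of this paper is to determine how far it controls the min-max width.

Let $g$ be a Riemannian metric on $S^3$. A \textit{sweepout} is a smooth family of embedded two-spheres $\Sigma_t=\partial\Omega_t$, $0<t<1$, which shrink to points at both ends while $\Omega_t$ passes continuously from $\varnothing$ to $S^3$. Writing $|\Sigma|$ for area, the \textit{width} is
\[
W(S^3,g)=\inf_{\{\Sigma_t\}}\ \sup_t|\Sigma_t|,
\]
where the infimum is over all sweepouts.

Marques and Neves \cite{MN} proved that $W\le4\pi$ if the scalar curvature satisfies $R\ge6$ and the Ricci curvature is positive. Montezuma \cite{Mon} showed that $R\ge6$ alone allows arbitrarily large widths. His metrics are modelled on the full binary tree of depth $m$; their volume has order $2^m$ and their width is at least a constant times $m$. Sweeney \cite{Sw} later used related examples to study the stability of the rigidity theorem in \cite{MN}. In the other direction, Liokumovich and Maximo \cite{LM} found Morse functions for which each \emph{component} of a level set has bounded area.

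These results leave open whether the width can grow faster than the logarithm of the volume, and even whether it can be unbounded at bounded volume. Our main result answers both questions. Throughout, $c$ and $C$ denote positive universal constants unless a dependence is stated.

\subsection*{Theorem A}
\textit{Every metric $g$ on $S^3$ with $R\ge6$ and volume $V$ satisfies
\[
W(S^3,g)\le8\pi\log_2(2+V)+C .
\]
Conversely, for every $V>0$ there is a metric on $S^3$ with $R\ge6$, volume at most $V$ and width at least $c\log(2+V)$.}

\subsubsection*{Remark} The upper bound is the new part. It shows that the exponential volume of Montezuma's examples cannot be avoided. The lower bound comes from those examples when $V$ is large, and from Berger spheres, whose widths were studied in \cite{AM}, when $V$ is small.

\medskip
For a closed three-manifold $(M,g)$, let $\omega(M,g)$ be the infimum of $\sup_tP(\Omega_t)$ over all families of sets of finite perimeter $P$ that pass from $\varnothing$ to $M$, continuously in volume. This is the \textit{Almgren--Pitts width}. (The families we construct have no concentration of mass, so that condition may be added to the definition.) On $S^3$ we have $\omega\le W$.

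\subsection*{Theorem B}
\textit{Let $(M^3,g)$ be closed and connected, of volume $V$, and put $\beta=1+b_1(M)$.
\begin{enumerate}
\item[(i)] If $R\ge0$, then $\omega(M,g)\le23\,\beta^{1/3}V^{2/3}$.
\item[(ii)] If $R\ge6$, then $\omega(M,g)\le4\pi\log_2^+(V/\beta)+125\,\beta$.
\end{enumerate}
Conversely, for every $V>0$ and every integer $\beta\ge1$ there is a closed three-manifold, a sphere if $\beta=1$, with $R\ge6$, volume at most $V$, $1+b_1\le\beta$ and
\[
\omega\ge c\min\{\beta^{1/3}V^{2/3},\ \beta+\log^+(V/\beta)\}.
\]}

Inequalities like (i) are due to Guth \cite{Gu} for Euclidean domains and to Balacheff and Sabourau \cite{BS} for surfaces. Glynn-Adey and Liokumovich \cite{GAL} and Sabourau \cite{Sa} proved them under lower bounds on the Ricci curvature. With no curvature assumption they fail on $S^3$, see \cite{Gu,PS}. We know of no earlier version for scalar curvature.

The supremum of the isoperimetric profile is at most $\omega$, and our lower bounds for $\omega$ are proved through it. So Theorem B also gives the optimal order of that supremum.

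In contrast with the volume, the diameter gives no control. The drawstrings of Kazaras and Xu \cite{KX} yield the following.

\subsection*{Theorem C}
\textit{For all $m,\delta>0$ there is a metric on $S^3$ with $R\ge6$, diameter at most $\delta$ and $W\ge\omega\ge m$.}

\medskip
To prove Theorem B, we expand a small ball by the weak inverse mean curvature flow of Huisken and Ilmanen \cite{HI}, and we replace its jumps by local descents of area. Geroch monotonicity bounds the area of the moving surface in terms of the volume it has swept, as in Shi's isoperimetric inequality \cite{Shi}. When $R\ge6$ it also gives an absolute bound, as in the work of Xu \cite{Xu}. Whenever the unswept region disconnects, we finish the smaller parts first. This classical way of traversing a tree produces the logarithm.

These surfaces need not be spheres, and (i) is false for $W$. For Theorem A we cut $S^3$ along stable minimal spheres, as in \cite{LM}, and look for a good ordering of the pieces. The key step uses Theorem B and capillary surfaces to show that this decomposition cannot branch, at a given scale, inside a ball of small volume.

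We do not determine the best coefficient of $\log V$ in either theorem. That problem seems tied to the optimal systolic constant of a three-holed sphere, which is unknown \cite{Xu,HL}.

\subsection*{Organization} Section \ref{comb} contains the combinatorial tools. In Section \ref{examples} we prove the lower bounds and Theorem C. Section \ref{flow} proves the upper bounds of Theorem B. Section \ref{stable} relates stable spheres to volume, and Section \ref{spheres} completes the proof of Theorem A.

\section{Combinatorial results}\label{comb}

\subsection{Definition} For a set $Y$ of vertices of a finite graph $G$, let $\partial Y$ be the set of edges with exactly one end in $Y$. Put $i(G)=\max_k\min\{\#\partial Y:\#Y=k\}$.

The next lemma is a form of the counting argument in \cite[Section 2]{Mon}.

\subsection{Lemma}\label{binary}
\textit{The full binary tree $T_m$ of depth $m\ge1$ has $i(T_m)\ge m/10$.}

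\begin{proof}
Let $d=\lfloor m/10\rfloor$. The indicator function of $Y$ is its value at the root plus a signed sum of the indicators of the subtrees below the edges of $\partial Y$. So if $\#\partial Y\le d$, then $\#Y$ is $0$ or $\#T_m$, plus at most $d$ terms taken from the $2m$ numbers $\pm(2^j-1)$, $1\le j\le m$. This gives at most $2\binom{2m+d}{d}\le2(21e)^{m/10}<2^{m+1}$ values, while $k$ takes $2^{m+1}$ values.
\end{proof}

\subsection{Definition} Let $T$ be a finite tree whose vertices have positive \textit{volumes} and whose edges have positive \textit{weights}. For a subtree $X$, let $\out(X)$ be the total weight of $\partial X$. An ordering of the vertices of $X$ has a cost: the largest total weight of the edges of $X$ that join an initial segment to its complement. The \textit{cutwidth} $\cw(X)$ is the least cost of an ordering.

A \textit{branch} is a component of $T$ minus one edge, called its \textit{root edge}. A \textit{$t$-cluster} is a component of $T$ minus all edges of weight less than $t$.

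\subsection{Lemma}\label{path}
\textit{Let $Z_1,\dots,Z_l$ be disjoint subtrees of a subtree $X$, each adjacent to the next, with $\out(Z_i)\le a$. Then
\[
\cw(X)\le a+\max\{\cw(Z_i),\cw(Y)\},
\]
where $1\le i\le l$ and $Y$ ranges over the components of $X\setminus\bigcup Z_i$.}

\begin{proof}
Each $Y$ is adjacent to exactly one $Z_i$. List $Z_1$, then the components adjacent to it, then $Z_2$, and so on, ordering each block optimally. While we list $Z_i$ or a component adjacent to it, each cut edge lies in the current block or in $\partial Z_i$.
\end{proof}

\subsection{Proposition}\label{tree}
\textit{Suppose that $T$ has total volume $V$, that all weights are at most $4\pi/3$, and that $\out(\{x\})\le8\pi$ for each vertex $x$. Suppose also that, for some $c_0>0$ and all $t>0$,
\begin{equation}\label{star}
\out(Z)\le\tfrac52t\quad\text{for each $t$-cluster $Z$ in a branch of volume at most $c_0t^{3/2}$.}
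\end{equation}
Then $\cw(T)\le8\pi\log_2(2+V)+C(c_0)$.}

\begin{proof}
If $Z$ is as in \eqref{star}, at most two edges of $\partial Z$ have weight at least $0.9t$.

We first show that such a $Z$ has $\cw(Z)\le125$. If $t>4\pi/3$, it is a single vertex. Otherwise put $t'=t/0.9<5$. The $t'$-clusters in $Z$ are joined by edges of weight at least $0.9t'$, so they form a path. By Lemma \ref{path}, $\cw(Z)$ exceeds the largest of their cutwidths by at most $5t'/2$. Iterating gives $\cw(Z)\le\frac52\cdot5\sum_{j\ge0}0.9^j=125$.

Next, let $f(t)$ be the largest cutwidth of a branch $B$ with root weight less than $t$ and volume at most $c_0t^{3/2}$, and $f(t)=0$ if there is none. Such a $B$ is a union of $t$-clusters. Form a path of them by starting at the root edge and always entering the sub-branch of largest volume. The components $Y$ left over are branches with root weight less than $t$ and volume at most $c_0t^{3/2}/2\le c_0(0.9t)^{3/2}$.

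In each $Y$, take the $t$-clusters that can be reached from the one at its root edge through edges of weight at least $0.9t$. They form a path, and the components they leave have root weight less than $0.9t$. Two applications of Lemma \ref{path} give
\[
f(t)\le5t+\max\{125,f(0.9t)\}.
\]
Since $f$ vanishes for small $t$, we get $f(5)\le375$.

Finally, in $T$ or in any branch, follow a path of single vertices, again always entering the sub-branch of largest volume. At a cost of $8\pi$, Lemma \ref{path} reduces the problem to branches of at most half the volume. Hence $\cw(T)\le8\pi j+375$ for any $j\ge1$ with $2^{-j}V\le c_05^{3/2}$.
\end{proof}

\section{Constructing the examples}\label{examples}

As in \cite{Mon}, the construction of Gromov and Lawson \cite{GL} gives three blocks with $R\ge6$. They are three-spheres with one, two or three holes, and they have identical cylindrical collars. Lengthen the collars until all three have the same volume $v_0$, and fix orientation-reversing isometries between the boundary spheres.

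For a connected graph $G$ with degrees in $\{1,2,3\}$, glue one block for each vertex according to $G$. The resulting closed manifold $M_G$ has $R\ge6$, volume $v_0\#G$ and $b_1(M_G)=b_1(G)$. It is a sphere when $G$ is a tree.

\subsection{Proposition}\label{lower}
\textit{$\omega(M_G)\ge c\,i(G)$.}

\begin{proof}
Let $k$ realize $i(G)$. Every family from $\varnothing$ to $M_G$ contains a set $\Omega$ of volume $kv_0$. Let $x_v$ be the fraction of the block $v$ that it fills, and let $Y=\{v:x_v>1/2\}$. Apply the relative isoperimetric inequality in each block, and in the union of the two blocks at each edge of $\partial Y$. There are finitely many isometry types of such regions, and each block is used at most four times. Thus
\[
P(\Omega)\ge c\Big(\#\partial Y+\sum_v\min\{x_v,1-x_v\}\Big)\ge c\big(\#\partial Y+|\#Y-k|\big).
\]
Adding or removing one vertex changes $\#\partial Y$ by at most $3$, so $i(G)\le\#\partial Y+3|\#Y-k|$.
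\end{proof}

\subsection{The lower bound in Theorem B} For $\beta\ge4$, take a cubic expander graph with $2(\beta-2)$ vertices \cite{Bo}. For $\beta\le3$, take the round sphere. This gives a manifold with $1+b_1\le\beta$, volume at most $C\beta$ and $\omega\ge c\beta$. Shrinking the metric preserves $R\ge6$, so we obtain volume at most $V$ and $\omega\ge c\min\{\beta,\beta^{1/3}V^{2/3}\}$.

For large $V$, Lemma \ref{binary} and Proposition \ref{lower} also give spheres of volume at most $V$ with $\omega\ge c\log V$. The better of the two examples has the required width. \qed

\subsection{The lower bound in Theorem A} Since $W\ge\omega$, it remains to bound $W$ from below at arbitrarily small volume. Scale the Hopf fibers of the round sphere by $\tau\in(0,1]$. Then $R=8-2\tau^2\ge6$ and the volume is $2\pi^2\tau$. The Hopf map is a Riemannian submersion onto a sphere of area $\pi$.

Every sweepout contains a sphere $\Sigma$ that bisects the volume. Any two fibers are linked, so all the fibers that miss $\Sigma$ lie on the same side of it. Hence the projection of $\Sigma$ covers at least half of the base, and $W\ge\pi/2$. \qed

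\subsection{Proof of Theorem C} Start with a sphere $(M_{T_k},g)$ having $\omega>m+1$, and a $\delta/4$-dense embedded closed curve in it. By \cite[Theorem 1.1 and Section 2]{KX}, for each $\rho>0$ there is a metric $g'$ with $R\ge6-\rho$ that equals $g$ outside a tube $U$ of radius less than $\rho$ around the curve. Moreover, the $g'$-diameter of $U$ tends to $0$ with $\rho$. So $g'$ has diameter less than $\delta$ for small $\rho$.

If $\{\Omega_t\}$ is a family for $g'$, then $\Omega_t\setminus U$ has $g$-perimeter at most $P_{g'}(\Omega_t)+|\partial U|_g$. Complete this family by shrinking the tube. This shows that $\omega(g')\ge\omega(g)-o(1)$ as $\rho\to0$. A slight rescaling restores $R\ge6$. \qed

\section{Upper bounds on the Almgren--Pitts width}\label{flow}

In this section $(M^3,g)$ is closed and connected, with $R\ge\kappa$ and $\kappa\in\{0,6\}$. We will construct a finite increasing chain of sets with small increments of volume. The first lemma turns such a chain into a continuous family.

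\subsection{Lemma}\label{interp}
\textit{For every $\delta>0$ there is $\varepsilon>0$ with the following property. If $G\subset G'$ have finite perimeter and $\vol(G'\setminus G)\le\varepsilon$, then they are joined by a continuous family with perimeters at most $|\partial^*G\cup\partial^*G'|+\delta$.}

\begin{proof}
Choose $\rho$ so small that geodesic spheres of radius at most $2\rho$ are smooth and have area at most $\delta/2$. Cover $M$ by balls $B(x_i,\rho)$, $1\le i\le n$. By the coarea formula there are balls $B_i=B(x_i,\rho_i)$, with $\rho<\rho_i<2\rho$, whose boundaries meet $G'\setminus G$ in area at most $\varepsilon/\rho$. For $i=1,\dots,n$ in turn, use the sets
\[
G\cup\big(G'\cap(B_1\cup\dots\cup B_{i-1}\cup B(x_i,s))\big),\qquad0\le s\le\rho_i.
\]
It suffices to take $\varepsilon=\rho\delta/(2n)$.
\end{proof}

\subsection{Lemma}\label{tube}
\textit{If a smooth closed surface $\Sigma\subset M$ has $|\Sigma|+\int_\Sigma H^2\le A$, then its $r$-neighborhood has volume at most $C(M,g,A)\,r$ for $r\le1$.}

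\begin{proof}
Embed $M$ isometrically in some $\R^n$. Simon's monotonicity inequality \cite[(1.3)]{Si} gives $r^{-2}|\Sigma\cap B|+\int_{\Sigma\cap B}H^2\ge c(M,g)$ for each Euclidean ball $B$ of radius $r$ centered on $\Sigma$. A maximal disjoint family of such balls therefore has at most $C(M,g,A)r^{-2}$ members. Enlarged by a fixed factor, they cover the neighborhood.
\end{proof}

\subsection{Definition} A \textit{region} is a connected open set $N\subset M$ with smooth boundary whose complement is nonempty and connected. For any open set with sufficiently regular boundary, put
\[
b(N)=\dim H_1(M,M\setminus N;\R),\qquad Q(N)=\int_{\partial N}\Big(H^2+\frac{2\kappa}3\Big).
\]
For a region, put also $L(N)=\max\{Q(N),\,16\pi(1+b(N))\}$.

By excision, $b$ is additive over components. If $M\setminus N$ is connected, then $H_1(M)\to H_1(M,M\setminus N)$ is onto. So, among such sets, $b$ is monotone under inclusion and at most $b_1(M)$. If $N$ is connected, then $H_1(\overline N,\partial N)\to\widetilde H_0(\partial N)$ is onto, so $\partial N$ has at most $1+b(N)$ components.

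\subsection{Proposition}\label{step}
\textit{Let $N$ be a region, $E=M\setminus\overline N$ and $d=\dist(\cdot,E)$. Let $r,\varepsilon,\eta>0$, and suppose that $\vol(N\cap\{d<4r\})\le\varepsilon$. Then there is a smooth open set $N'\subset N$, possibly empty, with connected complement, and there is a finite increasing chain of sets from $E$ to $M\setminus N'$ with increments of volume at most $\varepsilon$, such that the following hold. Here $p(N)$ is the largest perimeter in the chain.
\begin{enumerate}
\item[(a)] $Q(N')\le L(N)+\eta$ and $\frac{2\kappa}3\,p(N)\le L(N)+\eta$.
\item[(b)] $p(N)^{3/2}\le|\partial N|^{3/2}+\frac32L(N)^{1/2}\vol(N\setminus N')+\eta$.
\item[(c)] Each component of $N'$ is a region, and it omits some point at which $d\ge r$.
\end{enumerate}}

\begin{proof}
If $N\subset\{d<4r\}$, take $N'=\varnothing$. Assume otherwise, and write $L=L(N)$.

\smallskip\noindent\textit{Step 1: the flow.} Choose a smooth connected domain $D$ with $\{d\le3r\}\subset D\subset\{d<4r\}$; then $D\ne M$. Give $D$ a complete metric $\hat g\ge g$ that has conical ends and equals $g$ on $\{d\le3r\}$. By \cite[Theorem 3.1]{HI}, there is a proper, locally Lipschitz weak solution $u$ of inverse mean curvature flow on $(D,\hat g)$ with initial condition $E$. Put $E_t=\{u<t\}$ and $E_t^+=\operatorname{int}\{u\le t\}$, so $E_0=E$. We use the following facts from \cite[Sections 1, 4 and 5]{HI}, all in the metric $\hat g$.
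\begin{enumerate}
\item These sets have $C^{1,\alpha}$ boundaries, and $\partial E_s\to\partial E_t^+$ in $C^1$ as $s\downarrow t$. For $t>0$, the set $E_t$ minimizes $P(G)-\int_G|\nabla u|$ under compact variations in $D\setminus\overline E$. For almost every $t$, we have $E_t=E_t^+$ and $H=|\nabla u|$ almost everywhere on $\partial E_t$.
\item $E_t^+$ has least perimeter among precompact sets containing $E_t$. For $t>0$ we have $|\partial E_t|=e^t|\partial E_0^+|$. Also $\int_{\partial E_0^+}H^2\le\int_{\partial E}H^2$.
\item $E_t$ and $E_t^+$ are connected, and $D\setminus\overline{E_t^+}$ has no precompact component.
\item Put $h(t)=\int_{\partial E_t}H^2$ for $t>0$, and $h(0)=\int_{\partial E_0^+}H^2$. For $0\le s<t$,
\[
h(t)-h(s)\le\int_s^t\Big(4\pi\chi(\partial E_\tau)-\int_{\partial E_\tau}R-\tfrac12h(\tau)\Big)d\tau .
\]
\end{enumerate}

Let $T\ge0$ be the infimum of the times at which $\overline{E_t^+}$ meets $\{d\ge r\}$ or $M\setminus\overline{E_t^+}$ is disconnected. It is finite by properness. By (1), one of the two events occurs at time $T$.

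Suppose $T>0$. For $t<T$ the flow lies where $\hat g=g$, and $\partial E_t^+$ has at most $1+b(N)$ components. So $4\pi\chi(\partial E_t)\le L/2$ for almost every $t<T$. By (2) and (4), the function $q(t)=h(t)+\frac{2\kappa}3e^t|\partial E_0^+|$ satisfies $q(0)\le L$ and
\[
q(t)-q(s)\le\tfrac12\int_s^t(L-q(\tau))\,d\tau,\qquad0\le s<t\le T.
\]
Hence $q\le L$ on $[0,T]$. The coarea formula and H\"older's inequality now give
\[
\vol(E_T\setminus E)\ge\int_0^T\!\!\int_{\partial E_t}\frac1H\,dt\ge\int_0^T\frac{|\partial E_t|^{3/2}}{L^{1/2}}\,dt .
\]
Together with (2), this yields
\begin{equation}\label{ET}
Q(E_T)\le L,\qquad|\partial E_T|^{3/2}\le|\partial N|^{3/2}+\tfrac32L^{1/2}\vol(E_T\setminus E).
\end{equation}
These inequalities are trivial if $T=0$.

\smallskip\noindent\textit{Step 2: the descent.} From now on $P$ is the perimeter for $g$. We use repeatedly that $P(G\cap G')+P(G\cup G')\le P(G)+P(G')$.

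Let $F_1$ be the largest minimizer of $P$ among the sets between $E_T$ and $E_T^+$. If $F_1\subset\{d\le2r\}$, then by (2)
\[
P(F_1)=P_{\hat g}(F_1)\ge P_{\hat g}(E_T^+)\ge P(E_T^+),
\]
so $F_1=E_T^+$. Thus either $F_1=E_T^+$, or $F_1$ has positive volume in $\{d>2r\}$.

Given $F_j$, let $F_{j+1}$ minimize $P$ among the sets $G\supset F_j$ with $\vol(G\setminus F_j)\le\varepsilon$. Stop the first time that $\vol(F_{j+1}\setminus F_j)<\varepsilon$, and put $F=F_{j+1}$. This happens after finitely many steps, and all these sets have perimeter at most $P(E_T)$. We claim that
\begin{equation}\label{inward}
P(G)\ge P(F_j)\qquad\text{whenever }E_T\subset G\subset F_j .
\end{equation}
This holds for $j=1$ by definition. If it holds for $j$ and $E_T\subset G\subset F_{j+1}$, then
\[
P(G)\ge P(G\cap F_j)+P(G\cup F_j)-P(F_j)\ge P(F_{j+1}).
\]

By the stopping rule, adding a set of small volume to $F$ does not decrease $P$. Combining this with \eqref{inward}, we see that $P(G)\ge P(F)$ for every $G\supset E_T$ that differs from $F$ only in a small ball.

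\smallskip\noindent\textit{Step 3: regularity.} By (1), or by smoothness if $T=0$, there is $\Lambda$ such that every $G$ differing from $F$ only in a small ball satisfies
\[
P(G)\ge P(G\cup E_T)+P(G\cap E_T)-P(E_T)\ge P(F)-\Lambda\vol(E_T\setminus G).
\]
So $F$ is an almost minimizer of perimeter. Its boundary is $C^{1,\alpha}$ with bounded mean curvature, hence locally a $W^{2,2}$ graph, and the same is true of $\partial E_T$. Away from $\partial E_T$ the surface $\partial F$ is minimal. Almost everywhere on $\partial F\cap\partial E_T$, the two graphs have the same second derivatives. Therefore $Q(F)\le Q(E_T)$. Also $F$ is connected, since removing a component disjoint from $E_T$ would contradict \eqref{inward}.

Approximate $\partial F$ from outside by a smooth surface, in $C^1$ and in $W^{2,2}$, and let $N'$ be its exterior. If $F=M$, let $N'=\varnothing$. The chain is $E\subset F_1\subset\dots\subset F\subset M\setminus N'$. Its first increment lies in $N\cap\{d<4r\}$. For a close enough approximation, (a) and (b) follow from \eqref{ET}.

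The components of $N'$ are regions because $M\setminus N'$ is connected. If $\overline F$ meets $\{d\ge r\}$, then (c) holds. If not, then $F_1=E_T^+$ and $M\setminus\overline{E_T^+}$ is disconnected. By (3), each of its components contains a point outside $D$. A component of $N'$ lies in only one of them, so (c) holds again.
\end{proof}

\subsection{The upper bounds in Theorem B} Take $\kappa=0$ for (i) and $\kappa=6$ for (ii). Put $\lambda=6\sqrt{\pi\beta}$. Fix $\delta>0$, and take $\varepsilon$ from Lemma \ref{interp}. By Lemma \ref{tube}, choose $r$ so that the hypothesis of Proposition \ref{step} holds for every region with $Q(N)\le16\pi\beta+1$ and $|\partial N|\le(\lambda V)^{2/3}+1$. Below, $o(1)$ tends to $0$ with $\eta$ while these choices stay fixed.

Give each region the size
\[
\mu(N)=\vol(N)/V+b(N)/\beta<2.
\]
To \textit{sweep} $N$, apply Proposition \ref{step}, and then sweep the components of $N'$ one after another in order of increasing size. We begin with the complement $N_0$ of a geodesic ball of radius $\eta$. It has $Q(N_0)=16\pi+o(1)$ and $|\partial N_0|=o(1)$.

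Fix a finite $r/3$-dense subset of $M$. By (c), the number of its points at distance more than $r/2$ from $M\setminus N$ drops when we pass from $N$ to a component of $N'$. So the recursion has depth bounded independently of $\eta$. Induction with (a) and (b) gives
\begin{equation}\label{apriori}
L(N)\le16\pi\beta+o(1),\qquad p(N)\le(\lambda V)^{2/3}+o(1)
\end{equation}
for every region that occurs. Thus the proposition always applies when $\eta$ is small, and we obtain a finite chain of sets that ends at $M$.

Consider a moment at which the proposition is being applied to $N$, and let $N_0\supset N_1\supset\dots\supset N$ be the regions that led to it. Divide this sequence into runs numbered $0,\dots,K$, starting a new run at $N_{i+1}$ whenever it is not the last component of $N_i'$. Let $A_k$ and $Z_k$ be the first and last regions of run $k$. A component that is not last has at most half the size of its parent, so
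\begin{equation}\label{halving}
\vol(A_k)\le2^{1-k}V,\qquad b(A_k)\le2^{1-k}\beta .
\end{equation}
The regions still waiting to be swept are components of some $Z_k'$, $k<K$, other than $A_{k+1}$. So the current perimeter is at most
\[
\Pi_K,\qquad\text{where }\ \Pi_j=\sum_{k<j}\big(|\partial Z_k'|-|\partial A_{k+1}|\big)+p(Z_j).
\]
Consecutive sets of the chain share the boundaries of the waiting regions. Hence Lemma \ref{interp} gives a continuous family whose perimeters at this stage are at most $\Pi_K+p(N)+\delta$.

Summing (b) along run $k$ gives $p(Z_k)^{3/2}\le|\partial A_k|^{3/2}+\lambda\vol(A_k)+o(1)$. Consequently
\begin{equation}\label{runs}
\Pi_0\le(\lambda V)^{2/3}+o(1),\qquad\Pi_k-\Pi_{k-1}\le(\lambda\vol(A_k))^{2/3}+o(1).
\end{equation}
By \eqref{apriori}, \eqref{halving} and \eqref{runs},
\[
\omega(M,g)\le\Big(2+\frac1{1-2^{-2/3}}\Big)(36\pi\beta)^{1/3}V^{2/3}+\delta .
\]
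The numerical coefficient is less than $23$, and $\delta$ is arbitrary. This proves (i).

For (ii), let $k_0\ge0$ be the least integer with $2^{1-k_0}V\le\beta$, so that $k_0\le2+\log_2^+(V/\beta)$. Let $j=\min\{K,k_0\}$. Four times the boundary area of any region is at most its $Q$, and $Q$ is additive over components. By (a), $L$ increases by at most $\eta$ from a region to each of its successors. Thus, up to $o(1)$,
\begin{align*}
4\Pi_j&\le\sum_{k<j}\big(L(A_k)-Q(A_{k+1})\big)+L(A_j)\\
&\le Q(N_0)+16\pi\sum_{k\le j}(1+b(A_k))\le16\pi(k_0+2+4\beta).
\end{align*}
By \eqref{halving} and \eqref{runs}, $\Pi_K-\Pi_j\le(\lambda\beta)^{2/3}/(2^{2/3}-1)+o(1)$, which is less than $9\beta$. By (a) and \eqref{apriori}, $p(N)\le4\pi\beta+o(1)$. Adding these bounds gives $\omega\le4\pi\log_2^+(V/\beta)+(36\pi+9)\beta$, and (ii) follows. \qed

\section{Stable spheres and volume}\label{stable}

We now prove the geometric statement behind \eqref{star}. We need two known facts about a compact orientable three-manifold $X$ with $R>0$ and minimal boundary. For $U\subset X$, let $P(U)$ be its perimeter in the interior of $X$. Let $w_e(U)$ be the area of its trace on a union $e$ of boundary components.

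\subsection{Doubling}\label{doubling} Choose some components of $\partial X$. There is a metric with $R>0$, arbitrarily $C^0$-close to the given one and equal to it outside a small collar of these components, whose double along them is smooth. This goes back to Gromov and Lawson; see \cite[Section 3]{BH}.

\subsection{Capillary surfaces}\label{capillary} Take constants $\theta_e\in(-1,1)$, one for each boundary component. The functional $P+\sum\theta_ew_e$ is lower semicontinuous. Suppose that $U$ is stationary for it, and minimizes it in all small balls up to an error $O(\rho^3)$, where $\rho$ is the radius. By Taylor's regularity theorem \cite{Ta} (see also \cite[Section 2]{Li}), the interface of $U$ is a smooth, properly embedded minimal surface, meeting each $e$ at a constant angle.

On a component $S$ of the interface, the index form $I(f,f)$ is $\int_S|\nabla f|^2$ plus integrals of multiples of $f^2$ over $S$ and $\partial S$. The Gauss equation and the Gauss--Bonnet theorem give
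\begin{equation}\label{GB}
I(1,1)\le2\pi\chi(S)-\tfrac12\int_SR<2\pi\chi(S),
\end{equation}
see \cite{Li,Lo}. In particular, a stable component is a sphere or a disc.

A component of index at most one has at most seven boundary circles. We recall the argument, which is in \cite{Lo}. Let $S$ have genus $\gamma$ and $k$ boundary circles. Cap it off to a closed Riemann surface, and take a nonconstant holomorphic map $\psi$ to $S^2$ of degree at most $(\gamma+3)/2$. By Hersch's trick we may assume that its coordinates are orthogonal on $S$ to the first eigenfunction of $I$. Summing $I(\psi_i,\psi_i)\ge0$ and using \eqref{GB}, we get $4\pi(\gamma+3)>2\pi(2\gamma-2+k)$. Thus $k<8$.

\subsection{Proposition}\label{nobranch}
\textit{There is a universal $c_0>0$ with the following property. Let $g$ be a metric on $S^3$ with $R>0$, and let $B$ be a ball with minimal boundary and volume at most $c_0t^{3/2}$. Let $X\subset B$ be a connected domain bounded by minimal spheres, each of area at most $t$. Suppose that every closed stable minimal surface in the interior of $X$ has area at least $t$. Then $|\partial X|\le\frac52t$.}

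\begin{proof}
Rescale so that $t=1$, and suppose that $|\partial X|>5/2$. List the boundary spheres $e_1,e_2,\dots$ in order of decreasing area. Choose a union $\Gamma_0$ of some of the spheres $e_3,e_4,\dots$ with $1/2<|\Gamma_0|\le3/2$. Let $J$ be the collection formed by $e_1$, $e_2$ and the spheres of $\Gamma_0$. Since $X$ is simply connected, every properly embedded connected surface in it has two sides.

\smallskip\noindent\textit{Step 1. If $S\subset X$ is a properly embedded sphere or disc with $s=|S|<1/4$, then one side of $S$ meets $\partial X$ in area at most $3s$.}

Divide the boundary spheres into two groups, with total areas $a$ and $a'$. Minimize area among mod $2$ cycles in $X$ homologous to the first group. By the maximum principle, each component of the minimizer is a boundary sphere or an interior stable surface. If none is interior, the minimizer is one of the two groups. So every such cycle has area at least $\min\{1,a,a'\}$. This settles the case of a sphere.

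Now let $S$ be a disc with boundary on $e$. Its two sides meet $e$ in areas $f$ and $f'$, and contain other boundary spheres of total areas $m$ and $m'$. Closing up $S$ with either part of $e$ gives
\[
s+f\ge\min\{1,m,m'+|e|\},\qquad s+f'\ge\min\{1,m',m+|e|\}.
\]
If $s+f\ge m'+|e|$, then $m'+f'\le s$ and we are done. If $s+f\ge1\ge|e|$, then $f'\le s$. The second inequality then gives $m'\le2s$ or $m+|e|\le2s$, and we are done again. By symmetry, the only remaining case is $s+f\ge m$ and $s+f'\ge m'$. But then $|\partial X|=m+m'+|e|\le2|e|+2s<5/2$, which is excluded.

\smallskip\noindent\textit{Step 2. For every $U\subset X$ there is $x\in[0,1]$ such that}
\begin{equation}\label{equal}
\sum_{e\in J}\big|w_e(U)-x|e|\big|\le20P(U).
\end{equation}

Let $x$ be a median of the ratios $w_e(U)/|e|$, weighted by the areas $|e|$. Then there are $\sigma_e\in[-1,1]$ with $\sum_J\sigma_e|e|=0$ such that the left side of \eqref{equal} equals $\sum_J\sigma_ew_e(U)$. The functional $P-\frac1{20}\sum_J\sigma_ew_e$ vanishes at $\varnothing$ and at $X$, and we must show that it is nonnegative.

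A minimizer has perimeter at most $3.5/20<1/4$. Suppose its interface has a component $S$. By \ref{capillary}, $S$ is a sphere or a disc. Take the symmetric difference of the minimizer with the side of $S$ given by Step 1. This lowers $P$ by $|S|$ and changes the other term by at most $3|S|/20$, a contradiction. So the minimizer is $\varnothing$ or $X$.

\smallskip\noindent\textit{Step 3. There is a universal $\delta>0$ such that no $U\subset X$ satisfies}
\begin{equation}\label{half}
P(U)\le\delta,\qquad\tfrac13|\Gamma_0|\le w_{\Gamma_0}(U)\le\tfrac23|\Gamma_0| .
\end{equation}

If $|e_2|\le1/28$, let $X^+=X$. Otherwise let $X^+$ be a chain of $28$ copies of $X$, obtained by reflecting alternately in $e_1$ and $e_2$. It is simply connected. Let $\Gamma\subset\partial X^+$ be the union of the copies of $\Gamma_0$. In both cases, any seven spheres of $\Gamma$ have total area at most $|\Gamma|/2$.

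Given $Y\subset X^+$, apply Step 2 in each copy. On a sphere shared by two copies, the areas of the two traces differ by at most $P(Y)$, and the sphere has area more than $1/28$. So the values of $x$ in adjacent copies differ by at most $CP(Y)$. Hence there are a universal $K$ and a single $x\in[0,1]$ with
\[
\sum_{e\subset\Gamma}\big|w_e(Y)-x|e|\big|\le KP(Y).
\]
Suppose that $Y$ is a side of a connected surface $S$ with at most seven boundary circles. On the spheres of $\Gamma$ that $S$ misses, $w_e(Y)$ is $0$ or $|e|$. Thus $\min\{x,1-x\}|\Gamma|/2\le K|S|$. So one of the sides of $S$, which we call $Y_S$, satisfies
\begin{equation}\label{side}
w_\Gamma(Y_S)\le3K|S|.
\end{equation}

By \ref{doubling}, give $X^+$ a smooth metric with $R>0$ and minimal boundary, unchanged near $\Gamma$, that distorts areas by a factor at most $2$. Write $\hat P$ for its perimeter. Choose a smooth function $\Phi\ge0$ with $|\Phi'|\le1/4$ that vanishes on $[|\Gamma|/3,2|\Gamma|/3]$ and is at least $|\Gamma|/100$ outside $[|\Gamma|/4,3|\Gamma|/4]$. Consider
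\[
\mathcal E=\hat P+\Phi(w_\Gamma).
\]
(Minimization with prescribed wetted area is also used in \cite{HL}.) Since $|\Phi'|<1$, this functional is lower semicontinuous and has a minimizer $U^*$.

If $U$ satisfies \eqref{half}, its reflections form a set with $\mathcal E\le56\delta$. For small $\delta$, it follows that
\begin{equation}\label{middle}
\hat P(U^*)\le56\delta,\qquad\min\{w_\Gamma(U^*),|\Gamma|-w_\Gamma(U^*)\}\ge|\Gamma|/4\ge1/8 .
\end{equation}

Put $\theta=\Phi'(w_\Gamma(U^*))$. The set $U^*$ is stationary for $\hat P+\theta w_\Gamma$. A change in a ball of radius $\rho$ alters $w_\Gamma$ by $O(\rho^2)$, so $U^*$ minimizes this functional there up to $O(\rho^4)$. Hence \ref{capillary} applies. The second variation of $\mathcal E$ is $I$ plus $\Phi''$ times the square of the first variation of $w_\Gamma$. So $I\ge0$ on a subspace of codimension at most one, and each component $S$ of the interface has at most seven boundary circles.

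Up to complementation, $U^*$ is the mod $2$ sum of the sets $Y_S$. By \eqref{side}, the minimum in \eqref{middle} is therefore at most $6K\hat P(U^*)\le336K\delta$. This is a contradiction when $\delta$ is small.

\smallskip\noindent\textit{Step 4.} By \ref{doubling}, the double of $B$ has a metric with $R>0$ that is $C^0$-close to the doubled metric. It is a three-sphere of volume at most $3c_0$. Apply Theorem B(i) and restrict to $X$. We obtain a continuous family $U_\tau$ from $\varnothing$ to $X$ with $P(U_\tau)\le\delta':=Cc_0^{2/3}$. The trace inequality gives
\[
|w_{\Gamma_0}(U_\tau)-w_{\Gamma_0}(U_{\tau'})|\le2P(U_\tau\triangle U_{\tau'})+C(X,g)\vol(U_\tau\triangle U_{\tau'}).
\]
For $\tau'$ close to $\tau$ this is at most $5\delta'$. Choose $c_0$ so that $\delta'<\min\{\delta,1/30\}$. The interval in \eqref{half} has length more than $1/6$, so $w_{\Gamma_0}(U_\tau)$ cannot jump over it. This contradicts Step 3.
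\end{proof}

\section{Upper bounds on the width}\label{spheres}

A \textit{system} is a finite disjoint union of smooth two-spheres in $S^3$. A \textit{singular isotopy} is a family of systems that is a smooth isotopy except at finitely many times. At each of those times it changes as the level sets of a Morse function do at a critical point. Thus a sphere appears or vanishes, one sphere pinches into two, or two spheres merge into one.

We use the following result of Liokumovich and Maximo \cite[Sections 2 and 3]{LM}; see also \cite[Section 4]{LW}. It rests on the min-max theorem of \cite{KLS} and on mean curvature flow with surgery \cite{HK}. Recall that a metric is \textit{bumpy} if no closed immersed minimal surface has a nontrivial Jacobi field.

\subsection{Theorem}\label{pieces}
\textit{Let $g$ be a bumpy metric on $S^3$ with $R\ge6$. Cut $S^3$ along a maximal disjoint family of stable minimal spheres, and let $K$ be one of the pieces. Then the interior of $K$ contains a minimal sphere $\Sigma$ with $|\Sigma|\le4\pi$. For every $\varepsilon>0$, each side $Y$ of $\Sigma$ in $K$ is swept out by a singular isotopy from $\Sigma$ to $\partial Y\setminus\Sigma$, which may be empty, through systems of total area at most $|\Sigma|+\varepsilon$.}

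\medskip
In particular $|\partial K|\le8\pi$. The next lemma converts systems into single spheres by the classical light bulb trick.

\subsection{Lemma}\label{tubing}
\textit{Let $\Omega_t$ pass continuously from $\varnothing$ to $S^3$. Suppose that the boundaries $\partial\Omega_t$ form a singular isotopy, are nonempty for $0<t<1$, and have area at most $A$. Then $W(S^3,g)\le A$.}

\begin{proof}
Given a system, choose in each complementary component disjoint arcs that join its boundary spheres in the pattern of a tree. The dual graph of the system is a tree, so attaching thin tubes along all the arcs produces one embedded sphere. We call it a \textit{tubing}. Its area and the volume it encloses are as close as we wish to those of the system.

Any two tubings of a system are isotopic through spheres that differ from the system only by thin tubes. Indeed, we may slide the end of one tube along another, after making it much thinner. So we may assume that in each complementary component both patterns are stars with the same center. The component is simply connected, so the two sets of arcs differ by isotopies and crossing changes. To change a crossing with an arc $\alpha$, pull the other strand along $\alpha$ to its outer end and pass it around the sphere there. No other arc in this component ends on that sphere, so the move is an isotopy. It costs arbitrarily little area if the tubes are thin.

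Between singular times, carry the arcs along by an ambient isotopy. Near a pinching or a merging, choose a tubing of the system with more spheres that uses the short arc through the critical point. Its tube serves as the neck of the other system. When a sphere appears or vanishes, join it to the rest by a single tube, and extend or retract the resulting thin finger. The previous paragraph connects these choices. For any $\varepsilon>0$ we obtain, after reparametrizing, a sweepout with areas at most $A+\varepsilon$.
\end{proof}

\subsection{The upper bound in Theorem A} Bumpy metrics are dense \cite{Wh}, and width and volume depend continuously on the metric. After a small perturbation and rescaling, we may assume that $g$ is bumpy. Every connected closed embedded stable minimal surface is a sphere of area at most $4\pi/3$. By curvature estimates and bumpiness, there are finitely many of them.

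List these spheres in order of increasing area, and keep each one that is disjoint from all those already kept. The result is a maximal disjoint family. Let $T$ be its dual tree, with the volumes of the pieces at the vertices and the areas of the spheres as weights. By Theorem \ref{pieces}, $\out(\{x\})\le8\pi$ for each vertex $x$.

A $t$-cluster corresponds to a domain $X$ bounded by minimal spheres of area less than $t$. Its interior contains no stable minimal sphere of area less than $t$. Indeed, such a sphere would be disjoint from all the spheres kept before it, so it would have been kept, and would not lie inside a cluster. A branch corresponds to a ball with minimal boundary. So Proposition \ref{nobranch} gives \eqref{star}, and Proposition \ref{tree} gives
\[
\cw(T)\le8\pi\log_2(2+V)+C .
\]

Add the pieces one at a time, in an optimal order. The union $\Omega$ of the pieces added so far always has $|\partial\Omega|\le\cw(T)$. To add the next piece $K$, take $\Sigma\subset K$ from Theorem \ref{pieces} and proceed as follows.

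First create a thin shell around $\Sigma$, by thickening a disc that grows in $\Sigma$ and pinching off the last hole. Next move the two boundary spheres of the shell through the two sides of $\Sigma$ by Theorem \ref{pieces}, stopping at close parallel copies of the spheres in $\partial K$. If a sphere of $\partial K$ does not border $\Omega$, move its copy onto it. If it does border $\Omega$, remove the thin shell between the sphere and its copy by reversing the first operation.

This is a singular isotopy from $\partial\Omega$ to $\partial(\Omega\cup K)$, with areas at most $\cw(T)+8\pi+\varepsilon$ for any prescribed $\varepsilon>0$. Lemma \ref{tubing} now gives $W(S^3,g)\le\cw(T)+8\pi$, which completes the proof. \qed

\end{document}
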